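# Sprinkling with random regular graphs of all degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Isaev, McKay, Southwell and Zhukovskii conjectured that the edge-disjoint union of two random regular graphs is asymptotically a uniform random regular graph whenever its degree $d$ tends to infinity. We prove this for all degrees and any fixed number of graphs, with total variation error $O(d^{-1/2}\log^2 d)$. We deduce their conjectured formula for the expected number of regular spanning subgraphs. More generally, we prove the Hasheminezhad–McKay formula for partitions of $K_n$ into any fixed number of regular factors.

## 1. Introduction

All graphs are simple and have vertex set $[n]$. We write $\mathcal G(n,d)$ for the uniform distribution on $d$-regular graphs, and always assume that $nd$ is even.

Let $d_1,\dots,d_k$ be positive integers with sum $n-1$. A *factorisation of type* $\mathbf d=(d_1,\dots,d_k)$ is an ordered partition of $K_n$ into spanning regular subgraphs of these degrees. Let $R(\mathbf d)$ be the number of such factorisations. With $\lambda_i=d_i/(n-1)$, put
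$$\widehat R(\mathbf d)=(2^{1/2}e^{1/4})^{k-1}\Big(\prod_i\lambda_i^{\lambda_i}\Big)^{\binom n2}\binom{n-1}{d_1,\dots,d_k}^{n}.$$

Let $(G_1,G_2)$ be a uniformly random pair of edge-disjoint regular graphs of degrees $d_1,d_2$. Isaev, McKay, Southwell and Zhukovskii [1, Conjectures 1.2, 1.1 and 1.6] conjectured the following.

* **(S1)** If $d_1+d_2\to\infty$, then $G_1\cup G_2$ can be coupled to equal a sample of $\mathcal G(n,d_1+d_2)$ with probability $1-o(1)$.
* **(S2)** If also $n-d_1,\ n-d_2\to\infty$, then $G_1$, $G_2$ and $G_1\cup G_2$ can simultaneously be coupled in this way to uniform regular graphs.
* **(S3)** For $0<h<d\le n-1$ and $\lambda=h/d$, the expected number of $h$-factors of $\mathcal G(n,d)$ is asymptotic to
$$2^{1/2}e^{1/4}\big(\lambda^\lambda(1-\lambda)^{1-\lambda}\big)^{nd/2}\binom dh^n.\tag{1.1}$$

Conjecture (S3) amounts to the case $k=3$ of the conjecture of Hasheminezhad and McKay [2] that $R(\mathbf d)\sim\widehat R(\mathbf d)$ whenever $k=o(n)$.

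### Previous results

The main theorem of [1] proves (S1) and (S2) in three ranges:

1. $d_1=1$, $d_2\to\infty$ and $d_2=o(n^{1/3})$, using work of Gao [3];
2. $\min\{d_1,d_2,n-d_1-d_2\}=\omega(n/\log n)$;
3. $d_1^2\,(n/\min\{d_2,n-d_2\})^{2d_1}\le\frac13\log n$.

Hollom, Lichev, Mond, Portier and Wang [4] treated even $n$ with $d_1,d_2\to\infty$ and $d_1+d_2=O(n^{1/10})$. They showed that the law of $G_1\cup G_2$ then depends asymptotically only on $d_1+d_2$, but not that it is uniform. Isaev and McKay [5] counted factors of polynomially large degree in suitable host graphs of linear minimum degree. Adler and Haber [6] found the limit law of the normalised number of $h$-factors of $\mathcal G(n,d)$ for fixed $d\ge3$. That law is nondegenerate, so the growth condition in (S1) is needed.

The formula $R\sim\widehat R$ is known for $k=2$ [7, 8]. It is proved in [2] in several ranges where all but one or two of the degrees are small. It is proved in [1] for $k=3$ when two degrees are $\omega(n/\log n)$.

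### New results

For $S\subseteq[k]$ write $d_S=\sum_{i\in S}d_i$.

**Theorem 1.** *For every $k\ge3$ there is a constant $C_k$ with the following property. Let $(G_1,\dots,G_k)$ be a uniformly random factorisation of any type $\mathbf d$. Partition $[k]$ into nonempty sets $I,J$, and put*
$$D=\min\{d_S: S\in\{I,J\},\ |S|\ge2\}.$$
*Then*
$$d_{\rm TV}\Big(\bigcup_{i\in I}G_i,\ \mathcal G(n,d_I)\Big)\le C_k\frac{\log^2D}{\sqrt D}.$$

The case $|J|=1$ gives sprinkling in any fixed number of rounds. The general case also controls the graph obtained after each intermediate round.

**Corollary 2.** *Conjectures (S1) and (S2) hold. Moreover, if $d_1\le d$, $d\to\infty$ and $n-d_1\to\infty$, then $\mathcal G(n,d_1)$ and $\mathcal G(n,d)$ can be coupled so that the first graph is contained in the second with probability $1-o(1)$.*

*Proof.* Put $d_3=n-1-d_1-d_2$, taking $d_2=d-d_1$ for the last assertion. If one of the three degrees is zero, all the laws concerned are exactly uniform. Otherwise apply Theorem 1 with $I=\{1,2\}$, $\{1\}$ or $\{2\}$, as needed. The corresponding values of $D$ are $d_1+d_2$, $n-1-d_1$ and $n-1-d_2$. Combine optimal couplings by sampling them independently given the factorisation. ∎

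The last assertion proves the nesting conjecture of Gao, Isaev and McKay [9] except when $d$ or $n-d_1$ is bounded. Earlier ranges are given in [1, 3, 4].

**Theorem 3.** *For every fixed $k\ge2$, we have $R(\mathbf d)=(1+o(1))\widehat R(\mathbf d)$ uniformly over all types $\mathbf d$. In particular, (S3) holds.*

We do not claim that the rate in Theorem 1 is optimal, and we do not treat growing $k$.

### Method

The density of the union with respect to $\mathcal G(n,d_I)$ is proportional to a number of edge colourings. When two edges are switched, the change in this number is governed by the correlation between their colours. We bound that correlation by recolouring long alternating closed trails. These trails can be counted almost exactly, because every colour class is regular and one is an expander (Sections 3 and 4). A Poincaré inequality of optimal order (Section 2) turns this local estimate into Theorem 1.

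Throughout, $n$ is sufficiently large, and implicit constants depend at most on $k$.

## 2. A Poincaré inequality for regular graphs

Let $\mu=\mathcal G(n,d)$. For a pair of vertices $a=\{u,u'\}$, let $M_a$ be the set of vertices outside $a$ adjacent to exactly one of $u,u'$. By regularity, exactly half of them are adjacent to $u$. Write $|M_a|=2s_a$.

The *$a$-fibre* of $G$ consists of the $\binom{2s_a}{s_a}$ graphs obtained by redistributing $M_a$ equally between $u$ and $u'$. Let $E_a$ denote averaging over $a$-fibres, and let $h_a=\mathrm{Id}-E_a$. Both are orthogonal projections on $L^2(\mu)$.

**Theorem 4.** *There is an absolute constant $C$ such that, for all large $n$, all $d$ and all real functions $f$,*
$$\operatorname{Var}_\mu f\le\frac Cn\sum_a\|h_af\|^2 .$$

The indicator of an edge shows that the order $1/n$ is optimal.

We use Caputo's reduction to triples [10]. Fu, Qin and Wang [11] applied it to binary matrices with arbitrary margins, and obtained the analogous inequality with $1$ in place of $C/n$. Polynomial mixing of the switch chain for all graphical degree sequences is proved in [12], and a sharp Poincaré inequality for sparse regular bipartite graphs in [13]. We claim no novelty for the general scheme. What we need is the extra factor $n$ for all regular degrees.

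### 2.1 Three parts

The next lemma gives a strict improvement, for equal row sums, of the three-row inequality of [11]. As there, we separate functions of the sizes from the other functions. The operator $K$ is in the spirit of Carlen, Carvalho and Loss [14].

Let $X$ be a set of $N$ elements with signs $\sigma_x=\pm1$. Write $\sigma(S)=\sum_{x\in S}\sigma_x$, and suppose that $\sigma(X)=3t$ with $t\in\mathbb Z$. Let $(S_1,S_2,S_3)$ be a uniformly random ordered partition of $X$, with empty parts allowed, subject to $\sigma(S_i)=t$ for all $i$. Define
$$Kf(S)=\mathbb E[f(S_1)\mid S_3=S].$$
This operator is self-adjoint, by exchangeability.

**Lemma 5.** *Every eigenvalue $\kappa$ of $K$ on mean-zero functions satisfies $|\kappa|\le1/2$. If $N\ne4$, then also $\kappa\le5/12$.*

*Proof.* Given $S_3$, let $M=X\setminus S_3$. Its size $m$ is even. Put $z_x=\sigma_x$ on $S_1$ and $z_x=-\sigma_x$ on $S_2$. Then $z$ is uniform among the $\pm1$ vectors on $M$ with sum zero.

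*A coupling.* More generally, let $z$ be uniform on a signed set $M$ subject to having $p$ entries $+1$ and $p'$ entries $-1$. Let $m=p+p'$ and $Y=|\{x:z_x=\sigma_x\}|$. Add one element of each sign to $M$, increase $p$ and $p'$ by one, and let $Y'$ be the corresponding variable.

Sample the two new coordinates from their joint law, independently of $z$. If they have the same value, flip a uniformly chosen old coordinate with that value. The resulting vector has the correct law, and $Y'-Y\in\{0,2\}$.

Each of the two outcomes with unequal new coordinates has probability $\frac{(p+1)(p'+1)}{(m+1)(m+2)}$. One gives $Y'=Y$ and the other gives $Y'=Y+2$. Hence
$$\mathbb P(Y'=Y+2)\le3/4\qquad\text{if }|p-p'|=1.\tag{2.1}$$
If $p=p'$, the new coordinates are equal with probability $m/(2m+2)$, and the flipped coordinate is then uniform in $M$. In that case
$$\mathbb P(Y'=Y+2\mid z)=\frac{m+2}{4(m+1)}+\frac{m-Y}{2(m+1)}=\frac12+\frac{m-2Y}{4(m+1)}.\tag{2.2}$$

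*The eigenvalues.* We use induction on $N$. Let $f$ be a mean-zero eigenfunction. Choose a maximal family of disjoint sign-preserving transpositions $\tau_1,\dots,\tau_j$ such that $g=\prod_i(1-\tau_i)f\ne0$.

These transpositions commute with $K$, so $Kg=\kappa g$. The function $g$ vanishes unless its argument contains exactly one element of each transposed pair. By maximality, $g$ is invariant under sign-preserving permutations of the other elements. Note that $|S|$ determines the number of elements of each sign in $S$.

*Case $j\ge2$.* Suppose $g(S_3)\ne0$. Then $g(S_1)\ne0$ requires two specified elements of $M$ to lie in $S_1$. This has probability at most $m/(4m-4)$, which is $1/2$ for $m=2$ and at most $1/3$ for $m\ge4$. Taking maximum norms gives $|\kappa|\le1/2$.

If $m=2$ and $g(S_1)\neq0$, then $S_1=M$, whose complement has size $N-2$. So for $N\ne4$, two consecutive transitions within the support of $g$ cannot both have $m=2$. Hence $\kappa^2\le1/6<(5/12)^2$.

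*Case $j=1$.* With $\tau_1=(x\,y)$, we have $g(S)=(\mathbf 1_{x\in S}-\mathbf 1_{y\in S})\phi(|S|)$. The domain of $\phi$ is an arithmetic progression with difference $2$. For $x\in S$ and $y\notin S$,
$$\kappa\,\phi(|S|)=-\tfrac12\,\mathbb E\big[\phi(|S_1|)\mid S_3=S,\ y\in S_1\big].$$
If $\phi$ is constant, then $\kappa=-1/2$. Otherwise let $\psi(w)=\phi(w+2)-\phi(w)$. Decreasing $|S|$ by $2$ adds one element of each sign to $M\setminus\{y\}$. So (2.1) gives $|\kappa|\,\|\psi\|_\infty\le\frac38\|\psi\|_\infty$.

*Case $j=0$.* Now $g(S)=\phi(|S|)$, and $\psi(w)=\phi(w+2)-\phi(w)$ is not identically zero. In particular both signs occur in $X$. Delete one element of each sign, and let $Y_1,Y_2,Y_3$ be the part sizes in the smaller system. The possible values of each $Y_i$ form exactly the domain of $\psi$. With $m=Y_1+Y_2$, equation (2.2) gives
$$\kappa\,\psi(Y_3)=-\mathbb E\Big[\psi(Y_1)\Big(\frac12+\frac{Y_2-Y_1}{4(m+1)}\Big)\,\Big|\,Y_3\Big].\tag{2.3}$$
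The weight in parentheses is nonnegative and has conditional mean $1/2$. Thus $|\kappa|\le1/2$.

By induction, $\mathbb E\,\psi(Y_1)\psi(Y_3)\ge-\frac12\mathbb E\,\psi(Y_3)^2$. Also $Y_1-Y_2=\sum_x\sigma_xz_x$, and for $m\ge2$ the covariance matrix of $z$ has norm $m/(m-1)$. Hence for even $m\ge2$,
$$\mathbb E[(Y_1-Y_2)^2\mid Y_3]\le\frac{m^2}{m-1}\le\frac49(m+1)^2.$$
The left side is zero for $m=0$. Multiply (2.3) by $\psi(Y_3)$, take expectations and apply Cauchy–Schwarz. This gives $\kappa\le\frac14+\frac14\cdot\frac23=\frac5{12}$. ∎

### 2.2 Proof of Theorem 4

Complementation preserves fibres, so assume $d\le n/2$. Put $H=\sum_ah_a$, and put $H_T=\sum_{a\subset T}h_a$ for each triple $T$ of vertices. Then
$$H^2=H+\sum_T(H_T^2-H_T)+\sum_{a\cap a'=\emptyset}h_ah_{a'},\tag{2.4}$$
where the last sum is over ordered pairs.

**Triples.** Let $T=\{1,2,3\}$. Each vertex outside $T$ with one or two neighbours in $T$ gives a *column*, namely its adjacency vector in $\{0,1\}^T$. If $G[T]$ has one edge, add its degree vector as a further column. If it has two edges, add its degree vector minus $(1,1,1)$. Let $N_T$ be the number of columns.

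The *$T$-fibre* of $G$ consists of the $d$-regular graphs obtained by changing the columns while keeping the sum of each. Give a column of sum $1$ the sign $+$, and put it in $S_i$ if its $1$ is in position $i$. Give a column of sum $2$ the sign $-$, and put it in $S_i$ if its $0$ is in position $i$.

Regularity says exactly that $\sigma(S_1)=\sigma(S_2)=\sigma(S_3)$, so the $T$-fibre is the space of Lemma 5. The columns in $S_1\cup S_2$ correspond to the vertices of $M_{\{1,2\}}$, with the internal column standing for vertex $3$. Hence $E_{\{1,2\}}=\mathbb E[\,\cdot\mid S_3]$, and similarly for the other two pairs.

On mean-zero functions, $\sum_i\mathbb E[\,\cdot\mid S_i]=\Phi\Phi^*$, where $\Phi(f_1,f_2,f_3)=\sum_if_i(S_i)$ for mean-zero $f_i$. The operator $\Phi^*\Phi$ has diagonal blocks $\mathrm{Id}$ and off-diagonal blocks $K$. Its eigenvalues are therefore $1+2\kappa$ and $1-\kappa$. By Lemma 5, the nonzero eigenvalues of $H_T$ on the fibre are at least $1$, and at least $7/6$ if $N_T\ne4$. Consequently
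$$\sum_T\langle f,(H_T^2-H_T)f\rangle\ge\frac16\sum_a\mathbb E_\mu\Big[(h_af)^2\,\big|\{w\notin a:N_{a\cup\{w\}}\ne4\}\big|\Big].\tag{2.5}$$

If $s_a=0$, then $h_af=0$. Suppose $s_a\ge1$, and count the vertices $w$ with $N_{a\cup\{w\}}=4$.

* Suppose $d\ge20$. Such a $w$ has at least $d-6$ common neighbours with a fixed $u\in a$. So there are at most $d(d-1)/(d-6)\le3n/4$ of them.
* Suppose $d<20$. Having four columns forces $t=0$. The columns corresponding to $M_a$ form a nonempty set of total sign zero, so one of them is negative. That column has a $1$ at $w$ and a $1$ in $a$. Thus $w$ is within distance two of $a$, which leaves $O(1)$ choices.

So the right side of (2.5) is at least $\frac n{30}\langle f,Hf\rangle$.

**Disjoint pairs.** Let $a=\{u,u'\}$ and $a'=\{v,v'\}$ be disjoint. Encode an $a$-fibre by the vectors $z\in\{\pm1\}^{M_a}$ with sum zero. Let $Q_{aa'}$ act on each $a$-fibre with $a'\subseteq M_a$ as the orthogonal projection onto the span of $z_vz_{v'}-E_a(z_vz_{v'})$. Let it be zero on the other fibres. We claim that
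$$\langle h_af,h_{a'}f\rangle\ge-\tfrac12\|Q_{aa'}f\|^2-\tfrac12\|Q_{a'a}f\|^2.\tag{2.6}$$

Condition on the edges not meeting $a\cup a'$, on the presence of $uu'$ and $vv'$, and on the number of neighbours that each outside vertex has in $a$ and in $a'$. This fixes the number of edges between $a$ and $a'$. It suffices to prove (2.6) under this conditioning.

Let $\xi$ and $\xi'$ record the edges from $a$ and from $a'$, respectively, to the outside vertices. Then $E_a=\mathbb E[\,\cdot\mid\xi']$ and $E_{a'}=\mathbb E[\,\cdot\mid\xi]$. The row sums of the $2\times2$ adjacency matrix between $a$ and $a'$ are determined by $\xi$, and its column sums by $\xi'$. The probability of $(\xi,\xi')$ is proportional to the number of $0/1$ matrices with these margins.

If the matrix does not have exactly two ones, this number is always $1$. Then $\xi$ and $\xi'$ are independent, the projections commute, and the left side of (2.6) is nonnegative.

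If it has two ones, the number is $U+V$. Here $U=U(\xi)$ indicates row sums $(1,1)$, and $V=V(\xi')$ indicates column sums $(1,1)$. So $E_a$ maps functions of $\xi$ into $\operatorname{span}(1,V)$, and $E_{a'}$ maps functions of $\xi'$ into $\operatorname{span}(1,U)$.

Thus $W=\operatorname{span}(1,U,V)$ is invariant under both projections, and both of their products vanish on $W^\perp$. The component of $f$ in $W^\perp$ therefore contributes nonnegatively. Writing $P_W$ for the projection onto $W$, we get
$$\langle h_af,h_{a'}f\rangle\ge-\|h_aP_Wf\|\,\|h_{a'}P_Wf\|.$$
The operator $h_aP_W$ is the orthogonal projection onto the span of $h_aU$. On an $a$-fibre with $V=0$ we have $U=1$. On an $a$-fibre with $V=1$ we have $a'\subseteq M_a$ and $U=(1-z_vz_{v'})/2$. So $h_aU$ lies in the range of $Q_{aa'}$, and $\|h_aP_Wf\|\le\|Q_{aa'}f\|$. The same holds with $a,a'$ exchanged, which proves (2.6).

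On an $a$-fibre with $m=|M_a|\le2$, every $Q_{aa'}$ vanishes. For $m\ge4$ we have
$$\mathbb Ez_1z_2=-\frac1{m-1},\qquad \mathbb Ez_1z_2z_3z_4=\frac3{(m-1)(m-3)}.$$
So the functions $z_vz_{v'}$ have variance at least $8/9$. Their covariances are $O(1/m)$ for distinct intersecting pairs and $O(1/m^2)$ for disjoint pairs. Their correlation matrix thus has bounded absolute row sums, and hence bounded norm. It follows that $\sum_{a'}\|Q_{aa'}f\|^2=O(\|h_af\|^2)$.

Combining this with (2.4)–(2.6) gives
$$\|Hf\|^2\ge(n/30-O(1))\langle f,Hf\rangle.$$
So every nonzero eigenvalue of $H$ is $\Omega(n)$. A *switch* replaces disjoint edges $ux,u'y$ by non-edges $uy,u'x$, and stays within a $\{u,u'\}$-fibre. It is classical that switches connect all graphs with a given degree sequence. Hence $\ker H$ consists of the constants, and Theorem 4 follows. ∎

Write $G'\sim_aG$ for the $s_a^2$ switches that exchange two vertices of $M_a$ between $u$ and $u'$. They make the $a$-fibre a Johnson graph, whose Laplacian has spectral gap $2s_a$. Theorem 4 therefore gives
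$$\operatorname{Var}_\mu f\le\frac Cn\,\mathbb E_\mu\sum_{a:\,s_a>0}\frac1{s_a}\sum_{G'\sim_aG}\big(f(G)-f(G')\big)^2.\tag{2.7}$$

## 3. The effect of a switch on the number of colourings

In this section $\Gamma$ is a fixed $d$-regular graph, and $S$ is a set of at most $k$ colours with positive degrees $d_i$ summing to $d$. A *colouring* is an edge colouring of $\Gamma$ in which each colour $i$ forms a $d_i$-regular spanning subgraph. Let $Z_S(\Gamma)$ be the number of colourings, and let $\chi$ be a uniformly random one.

Put $\pi_i=d_i/d$. For vertex-disjoint edges $e,f$, define
$$\rho_{ij}=\frac{\mathbb P(\chi(e)=i,\ \chi(f)=j)}{\pi_i\pi_j},\qquad A^S_\Gamma(e,f)=\Big(\sum_j\pi_j\rho_{jj}\Big)^{1/2}.$$
Set $A^S_\Gamma=1$ if $Z_S(\Gamma)=0$. We always have $A^S_\Gamma\le\sqrt n$, and $A^S_\Gamma=1$ if $|S|=1$.

Suppose that a switch replaces $e,f$ by $e',f'$ and produces $\Gamma'$. Colourings of $\Gamma$ giving colour $j$ to both $e$ and $f$ correspond bijectively to colourings of $\Gamma'$ giving colour $j$ to both $e'$ and $f'$. Dividing by $\pi_j$ and summing over $j$ gives
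$$Z_S(\Gamma)\,A^S_\Gamma(e,f)^2=Z_S(\Gamma')\,A^S_{\Gamma'}(e',f')^2.\tag{3.1}$$

We now show that $A=A^S_\Gamma$ is close to $1$. Fix a colour $\star\in S$ of largest degree, call it *blue*, and put $b=d_\star\ge d/k$. Let $P_i$ be the adjacency matrix of colour $i$, divided by $d_i$. Call $\chi$ *expanding* if $P_\star$ has norm at most $\theta=0.995$ on $\mathbf 1^\perp$. Let $q_S(\Gamma)$ be the probability that $\chi$ is not expanding.

Let $\ell$ be the least odd integer with $\theta^{(\ell-1)/2}\le n^{-5}$, and put $L=3\ell=O(\log n)$. If $\chi$ is expanding, any alternating product of at least $\ell$ factors $P_i,P_\star$ has all entries within $n^{-5}$ of $1/n$.

Fix $i\ne\star$ and an edge $e=uv$ with $\chi(e)\in\{i,\star\}$. Given $\chi$, let $W_u,W_v$ be independent random walks of length $L$ from $u$ and $v$. They use the colours $i$ and $\star$ alternately, starting with the one that $e$ does not have. Each step chooses a uniform edge of the required colour.

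Let $\beta_i(e)$ be the probability, given $\chi$, that some edge occurs twice in the list consisting of $e$ and the $2L$ steps. Put $\beta_i(e)=0$ if $\chi(e)\notin\{i,\star\}$.

**Lemma 6.** *Suppose that $|S|\ge2$, $Z_S(\Gamma)>0$ and $q_S(\Gamma)\le n^{-10}$.*

*(a) If $d\ge\sqrt n$, then $A(e,f)=1+O(L^2/d^2)$ for all vertex-disjoint $e,f$.*

*(b) Summing over vertex-disjoint edges,*
$$\frac1{nd}\sum_{e,f}(A(e,f)-1)^2=O\Big(\frac1d+\frac{L^2}n+\sum_{i\ne\star}\pi_i\,\mathbb E\sum_e\frac{\beta_i(e)^2}{\pi_{\chi(e)}}\Big).$$

*Proof.* Fix $e=uv$, $f$ and $i\ne\star$, and put $r=d_i$.

**An exact identity.** Suppose $\chi(e)\in\{i,\star\}$. Call an outcome of $W_u$ *admissible* if it ends at $v$, repeats no edge, and uses neither $e$ nor $f$. Define $\varepsilon=\varepsilon_i(e,f,\chi)\in[1-n,1]$ by
$$1-\varepsilon=n\,\mathbb P(W_u\text{ is admissible}\mid\chi).$$
Every outcome of $W_u$ has probability $d_{\chi(e)}(rb)^{-(L+1)/2}$. So the number of admissible walks is a fixed multiple of $(1-\varepsilon)/\pi_{\chi(e)}$.

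Since $L$ is odd, an admissible walk together with $e$ is an alternating closed trail. Exchanging the two colours along it is an involution on pairs (colouring, admissible walk). It changes $\chi(e)$ and preserves $\chi(f)$. Hence, for every colour $j$,
$$\rho_{ij}(1-\bar\varepsilon_{ij})=\rho_{\star j}(1-\bar\varepsilon_{\star j}).\tag{3.2}$$
Here $\bar\varepsilon_{cj}=\mathbb E[\varepsilon\mid\chi(e)=c,\chi(f)=j]$, taken to be zero if the event is null.

**The size of $\varepsilon$.** Let $\eta=\eta_i(e,f)$ be the probability, given $\chi$, that $W_u$ or $W_v$ uses $f$. We claim that for expanding $\chi$,
$$|\varepsilon|\le n^{-4}+6(\beta_i(e)+\eta).\tag{3.3}$$
The walk $W_u$ ends at $v$ with probability within $n^{-5}$ of $1/n$. Divide its steps into three consecutive blocks of length $\ell$. If it ends at $v$ but is not admissible, at most two steps certify this, and some block contains neither of them.

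Fix that block and sum over its steps. This gives a factor at most $2/n$. The steps before the block form an initial segment of $W_u$. The steps after it, reversed, form an initial segment of $W_v$, with the same weight because the matrices $P_c$ are symmetric. Each block therefore contributes at most $\frac2n(\beta_i(e)+\eta)$, which proves (3.3).

**Proof of (a).** The first steps of the two walks differ from each other, from $e$ and from $f$. Consecutive steps differ because their colours do. For $t\ge2$, step $t$ of a walk equals a specified edge with probability at most $2/(rb)$, even given its first $t-2$ steps and the whole other walk. Thus $\beta_i(e)+\eta=O(L^2/(rb))$.

Non-expanding colourings contribute at most $n^3q_S(\Gamma)\le n^{-7}$ to $\rho_{cj}|\bar\varepsilon_{cj}|$. Since $\sum_{i,j}\pi_i\pi_j\rho_{ij}=1$, we have $\min\rho\le1\le\max\rho$. So (3.2) and (3.3) give
$$|\rho_{ij}-\rho_{\star j}|=O\Big(\frac{L^2}{d_id}\Big)\max\rho .$$
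The same holds with the roles of $e$ and $f$ exchanged. As $d\ge\sqrt n$, it follows that $\max\rho-\min\rho=o(\max\rho)$, so $\max\rho\le2$. Finally,
$$A^2-1=\sum_{i,j}\pi_i\pi_j(\rho_{jj}-\rho_{ij})=O\Big(\frac{L^2}d\sum_{i,j}\pi_i\pi_j\Big(\frac1{d_i}+\frac1{d_j}\Big)\Big)=O(L^2/d^2).$$

**Proof of (b).** In $L^2(\pi\otimes\pi)$, the arrays $(\sqrt{\rho_{jj}})_{i,j}$ and $(\sqrt{\rho_{ij}})_{i,j}$ have norms $A$ and $1$. Therefore
$$(A-1)^2\le\sum_{i,j}\pi_i\pi_j\big(\sqrt{\rho_{ij}}-\sqrt{\rho_{jj}}\big)^2\le4\sum_{i\ne\star}\pi_i\sum_j\big(\sqrt{\rho_{ij}}-\sqrt{\rho_{\star j}}\big)^2 .$$
Since $|1-\sqrt{1-x}|\le|x|$ for $x\le1$, equation (3.2) bounds the last square by $2\rho_{ij}\bar\varepsilon_{ij}^{\,2}+2\rho_{\star j}\bar\varepsilon_{\star j}^{\,2}$. Jensen's inequality now gives
$$(A(e,f)-1)^2\le8\sum_{i\ne\star}\pi_i\,\mathbb E\,\frac{\mathbf 1\{\chi(e)\in\{i,\star\}\}\;\varepsilon_i(e,f,\chi)^2}{\pi_{\chi(e)}\pi_{\chi(f)}}.$$

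Sum this over $e,f$, using (3.3) and $\sum_e1/\pi_{\chi(e)}=|S|nd/2$. The non-expanding colourings and the term $n^{-4}$ contribute $O(n^{-8}(nd)^2)$, which is negligible. The term $\beta_i(e)$ gives the last term in (b). It remains to show, for fixed $e,i$ and expanding $\chi$, that
$$\sum_f\frac{\pi_i}{\pi_{\chi(f)}}\,\eta_i(e,f)^2=O(1/d+L^2/n).\tag{3.4}$$

Only edges $f$ of a colour $c\in\{i,\star\}$ contribute, and for them $\pi_i/\pi_c\le1$. Fix $c$, and let $c'$ be the other of the two colours. Let $y\in\mathbb R^n$ be the sum, over both walks and all steps of colour $c'$, of the distribution of the position after that step.

Each of these distributions has entries at most $1/d_{c'}$, and so has squared norm at most $1/d_{c'}$. Two further steps contract its component in $\mathbf 1^\perp$ by a factor $\theta$. Summing geometric series gives
$$\|y\|_2^2=O(1/d_{c'}+L^2/n).$$
An edge $f=xx'$ of colour $c$ that is disjoint from $e$ cannot be a first step, so $\eta_i(e,f)\le(y_x+y_{x'})/d_c$. Summing over these edges,
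$$\sum_f\eta_i(e,f)^2\le\frac2{d_c}\|y\|_2^2=O\Big(\frac1{rb}+\frac{L^2}n\Big).$$
This proves (3.4). ∎

## 4. Estimates for a random factorisation

We now work in the setting of Theorem 1. By complementation assume $d_I\le d_J$. By increasing $C_k$, assume that $D$, and hence $n$, is large in terms of $k$.

View the factorisation as a colouring $\chi$ of $K_n$. For $S\in\{I,J\}$, let $\Gamma_S$ be the union of the colour classes in $S$. Given $\Gamma_I$, the colourings of $\Gamma_I$ and $\Gamma_J$ are independent and uniform.

**Lemma 7.** *Let $\star$ be a colour of degree $b$, and let $U$ be a set of other colours. Suppose that either*

* *$U=\emptyset$ and $b\ge n^{0.9}/k$, or*
* *$d_U\le n^{0.9}$ and $b\ge n/(3k)$.*

*Given any possible value of the colour classes in $U$, the norm of $P_\star$ on $\mathbf 1^\perp$ is at most $\theta$ with probability at least $1-n^{-20}$.*

*Proof.* Fix distinct vertices $u,v,v'$. For each $x\notin\{v,v'\}$, draw an arc from $\chi(vx)$ to $\chi(v'x)$. By regularity, the resulting digraph on $[k]$ is balanced, meaning that in-degrees equal out-degrees. Exchanging the colours of $vx$ and $v'x$ reverses the arc of $x$.

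Call this arc *free* if $x\ne u$, it is not a loop, and neither end lies in $U$. At most $2d_U+1$ non-loop arcs are not free. Condition on everything except the directions of the free arcs. These directions are then independent fair coins conditioned on the event $\mathcal B$ that the digraph is balanced.

We bound the probability of $\mathcal B$ for unconditioned coins. Let $\phi_{ij}$ be the net number of free arcs from $i$ to $j$, and choose an outcome in $\mathcal B$ minimising $\sum\phi_{ij}^2$. No directed cycle of colours has $\phi\ge2$ throughout, since reversing one arc on each of its pairs would decrease this sum.

Suppose $\phi_{ij}\ge2$. The set of colours reachable from $j$ through pairs with $\phi\ge2$ does not contain $i$. The net number of free arcs entering this set is at most $2d_U+1$, and each pair across its boundary contributes at least $-1$. Hence $\phi_{ij}\le2d_U+1+k^2$.

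A sum of at most $n$ independent signs takes a given feasible value $\phi$ with probability at least $2^{-|\phi|}/(n+1)$. Therefore
$$\mathbb P(\mathcal B)\ge\exp(-O(d_U+\log n)).$$

The blue neighbourhood of $u$ is fixed by the conditioning. The blue codegrees of $u,v$ and of $u,v'$ thus differ by $O(d_U+1)$ plus a signed sum of at most $n$ of the coins. Put $t=b^2n^{-1.01}$. By Hoeffding's inequality, under either hypothesis, the codegrees differ by more than $2t$ with conditional probability at most
$$2\exp\big(-t^2/(2n)+O(d_U+\log n)\big)\le e^{-\sqrt n}.$$

Take a union bound over $u,v,v'$, and let $B=bP_\star$. The off-diagonal entries in each row of $B^2$ are then within $2t$ of their average $b(b-1)/(n-1)$. So $B^2-\frac{b(b-1)}{n-1}\mathbf 1\mathbf 1^{\mathsf T}$ has absolute row sums $O(b+nt)=o(b^2)$. This proves the lemma. ∎

The next lemma is a switching estimate in the style of McKay [15].

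**Lemma 8.** *Suppose $d_I\le n^{0.9}$, and let $c\in I$. Let $F$ be an event of positive probability that prescribes colours from $I$ for some edges, with colour $c$ prescribed at most $nd_c/100$ times. For every other edge $uv$ of $K_n$,*
$$\mathbb P(\chi(uv)=c\mid F)\le1.1\,d_c/n .$$

*Proof.* The probability of an $I$-coloured graph $\Gamma$ is proportional to $Z_J(\overline\Gamma)$. We first show that switching two edges of the same colour changes a positive probability by a factor $1+o(1)$.

This is trivial if $|J|=1$. Otherwise Lemma 7, with $U=I$, gives $q_J(\overline\Gamma)\le n^{-20}$ for every $I$-coloured graph of positive probability. So Lemma 6(a) applies to $\overline\Gamma$, and (3.1) shows that the switched graph also has positive probability. Lemma 6(a) then applies to both sides of (3.1), giving the factor $1+o(1)$.

Now suppose that $F$ holds and $uv$ has colour $c$. Choose an ordered pair $(x,y)$ such that $xy$ is an unprescribed edge of colour $c$. Require $x$ and $y$ to lie outside the closed $\Gamma$-neighbourhoods of $u$ and $v$, respectively. The number of choices is at least
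$$nd_c-nd_c/50-2(d_I+1)d_c\ge0.97\,nd_c.$$
Replace $uv,xy$ by $ux,vy$, both of colour $c$. This preserves $F$, and each result arises in at most $d_c^2$ ways. So the conditional probability is at most $(1+o(1))d_c/(0.97n)$. ∎

**Lemma 9.** *Let $S\in\{I,J\}$ with $|S|\ge2$. The colouring of $\Gamma_S$ is expanding with probability at least $1-n^{-20}$.*

*Proof.* If $d_S\ge n^{0.9}$, use Lemma 7 with $U=\emptyset$. Otherwise $S=I$, Lemma 8 applies, and $b\ge D/k$ is large.

Let $X,Y\subseteq[n]$ with $1\le m=|X|+|Y|\le n$. Let $e(X,Y)$ count the pairs $(x,y)\in X\times Y$ with $xy$ blue. Put $j=\lceil bm/100\rceil$, and count the sequences of $j$ such pairs with distinct underlying edges.

By Lemma 8, the expected count is at most $(1.1\,bm^2/(4n))^j$. If $e(X,Y)\ge0.45\,bm$, the count is at least $(0.43\,bm)^j$. So this event has probability at most $(2m/(3n))^{bm/100}$.

There are $\binom{2n}m\le(3n/(2m))^{5m}$ choices of $(X,Y)$. Also $(2m/(3n))^m\le1/n$ for $1\le m\le n$, by log-convexity. The total failure probability is therefore at most $n^{6-b/100}\le n^{-20}$.

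Outside this event, every set of $m\le n$ vertices in the bipartite double cover of the blue graph has at least $0.1\,bm$ edges leaving it. By Cheeger's inequality, the second normalised eigenvalue of the cover is at most $1-0.1^2/2=\theta$. The normalised eigenvalues of the cover are those of $P_\star$ and their negatives, so the colouring is expanding. ∎

For the last estimate we expose the graph along the walks, following Broder and Shamir [16].

**Lemma 10.** *Suppose $|I|\ge2$ and $d=d_I<\sqrt n$. In the notation of Section 3 for $S=I$, and averaging also over $\Gamma_I$, every $i\in I\setminus\{\star\}$ satisfies*
$$\pi_i\,\mathbb E\sum_{e\in\Gamma_I}\frac{\beta_i(e)^2}{\pi_{\chi(e)}}=O\Big(\frac1d+\frac{dL^4}n\Big).$$

*Proof.* Put $r=d_i$. A given pair $e=uv$ has colour $c$ with probability $d_c/(n-1)$. So the left side is at most $nr\max_{c\in\{i,\star\}}\mathbb E[\beta_i(e)^2\mid\chi(e)=c]$. It suffices to prove
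$$\mathbb E[\beta_i(e)^2\mid\chi(e)=c]=O\Big(\frac{L^4}{n^2}+\frac1{nrb}\Big).\tag{4.1}$$

Given $\chi$, run two independent copies of the pair $(W_u,W_v)$. The left side of (4.1) is the probability that each copy, together with $e$, repeats an edge.

Expose the $4L$ steps one at a time. Every possible step of a given colour has the same probability. So conditioning on the history only conditions $\chi$ on the colours of $e$ and of the edges traversed. By Lemma 8, the next step uses a specified new edge with probability at most $1.1/n$.

A step therefore reaches an already seen vertex along a new edge with probability $O(L/n)$, where $u,v$ and $e$ count as seen from the start. This happens at least twice with probability $O(L^4/n^2)$. We may thus assume that the connected graph $\mathcal U$ formed by $e$ and all four walks has at most one cycle.

Regard a copy as a single two-sided walk through $e$. It never backtracks, because its colours alternate. If it repeats an edge, choose minimal initial segments of $W_u,W_v$ whose concatenation with $e$ is not a path. Call them a *witness*. Let $s,t$ be their lengths, and put $m=s+t$.

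The graph $F$ of a witness, including $e$, is a path with one further edge closing a cycle at one end. It has maximum degree at most $3$. It has $m$ edges other than $e$, and $m-1$ vertices other than $u,v$. By minimality, none of these $m-1$ vertices is a leaf. So $F$ is what remains of $\mathcal U$ after repeatedly deleting leaves other than $u,v$. In particular, the witnesses of the two copies have the same graph.

Let $j=\lfloor s/2\rfloor+\lfloor t/2\rfloor$ for the witness of the first copy. Each of the two colours occurs at least $j$ times in $F-e$, and $2j\le m\le2j+2$.

*Case $j\ge1$.* There are at most $(m+1)^2n^{m-1}$ possible witnesses with $m$ steps. The first copy follows a given one with probability at most $(1.1/n)^m$. There are at most $(m+1)2^m$ witnesses with the same graph $F$. Given $\chi$, the second copy follows each of these with probability at most $(rb)^{-j}$. The total is at most
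$$\frac1n\sum_{j\ge1}\Big(\frac{C'}{rb}\Big)^j=O\Big(\frac1{nrb}\Big)$$
for an absolute constant $C'$, since $b$ is large.

*Case $j=0$.* Here $s=t=1$, and $F$ is a triangle $uvx$ in which $ux$ and $vx$ have the same colour. The second copy's witness must then also have $s=t=1$. At their second steps, all four walks leave $F$ at $x$. As they never backtrack, they keep moving away from $F$ in a tree. So a copy can repeat an edge only if its two second steps coincide.

The first steps of the first copy meet with probability at most $1.1/n$. Given $\chi$, the probability that the first steps of the second copy meet and its second steps coincide is at most $1/(rb)$. This proves (4.1). ∎

## 5. Proof of Theorem 1

Let $\nu$ be the law of $\Gamma_I$, let $\mu=\mathcal G(n,d_I)$, and let $g=\sqrt{\nu/\mu}$. Then $\mathbb E_\mu g^2=1$, and $g(G)^2$ is proportional to $Z_I(G)Z_J(\overline G)$. By Cauchy–Schwarz,
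$$d_{\rm TV}(\nu,\mu)\le\tfrac12\|g-1\|\,\|g+1\|=\sqrt{\operatorname{Var}_\mu g}.\tag{5.1}$$

For a switch from $G$ to $G'$ that replaces $e,f$ by $e',f'$, put
$$A(G,G')=A^I_G(e,f)\,A^J_{\overline G}(e',f').$$
Applying (3.1) to $G$ and to $\overline G$ gives $g(G)A(G,G')=g(G')A(G',G)$. Hence
$$(g(G)-g(G'))^2\le2g(G)^2(A(G,G')-1)^2+2g(G')^2(A(G',G)-1)^2 .$$
Insert this in (2.7). Since $s_a$ is constant on $a$-fibres, the two terms contribute equally, and
$$\operatorname{Var}_\mu g\le\frac{4C}n\,\mathbb E_\nu\sum_{a:\,s_a>0}\frac1{s_a}\sum_{G'\sim_aG}(A(G,G')-1)^2.\tag{5.2}$$

Call $G=\Gamma_I$ *good* if both of the following hold:

* $q_S(\Gamma_S)\le n^{-10}$ for each $S\in\{I,J\}$ with $|S|\ge2$;
* if $|I|\ge2$ and $d_I<\sqrt n$, then $s_a\ge d_I/3$ for all $a$.

The first condition fails with probability $O(n^{-10})$, by Lemma 9 and Markov's inequality. If the second fails, some pair has at least $t=\lceil d_I/2\rceil$ common neighbours. By Lemma 8, this has probability at most
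$$n^2\binom nt(1.1\,d_I/n)^{2t}\le n^2(7d_I/n)^t\le n^{-10},$$
as $d_I\ge D$ is large. Since $A\le n$, graphs that are not good contribute $O(n^{-6})$ to (5.2).

For good $G$ we have $A^J=1+o(1)$, trivially if $|J|=1$ and by Lemma 6(a) otherwise. So
$$(A-1)^2=O\big((A^I-1)^2+(A^J-1)^2\big).$$
We bound the contribution of each $S\in\{I,J\}$ to (5.2). It is zero if $|S|=1$, so suppose $|S|\ge2$.

If $d_S\ge\sqrt n$, use Lemma 6(a) and $s_a\le d_S$. The contribution is
$$O\big(nd_S\cdot L^4/d_S^4\big)=O(\log^4d_S/d_S).$$

If $d_S<\sqrt n$, then $S=I$. Write $d=d_I$. A pair of edges $\{e,f\}$ arises from at most four choices of $(a,G')$, and $s_a\ge d/3$. By Lemmas 6(b) and 10, the contribution is
$$O\Big(\frac1d+\frac{dL^4}n\Big)=O(\log^4d/d).$$
The last step uses $n>d^2$ and the fact that $\log^4x/x$ decreases for large $x$.

Thus $\operatorname{Var}_\mu g=O(\log^4D/D)$, and (5.1) completes the proof. ∎

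## 6. Proof of Theorem 3

Write $\gamma(\mathbf d)=R(\mathbf d)/\widehat R(\mathbf d)$. We use three published results.

* **(E1)** $\gamma(d_1,d_2)\to1$ for all positive $d_1,d_2$ with sum $n-1$ [7, 8].
* **(E2)** Conjecture (S3) holds when $h,\ d-h=\omega(n/\log n)$ [1, Theorem 1.7]. With (E1), this gives $\gamma(d_1,d_2,d_3)\to1$ when two of the degrees are $\Omega(n)$.
* **(E3)** If $d=n-o(n)$ and $h,\ d-h=\Omega(n)$, then the number of $h$-factors of *every* $d$-regular graph is asymptotic to (1.1). This is [1, Corollary 3.2(b)] combined with Stirling's formula. The hypothesis of that corollary, that all codegrees are $d^2/n+o(d^3/n^2)$, is automatic here.

**A product formula.** Suppose $|I|,|J|\ge2$ and $d_I,d_J\to\infty$. For $G\sim\mathcal G(n,d_I)$, put $X=Z_I(G)$ and $Y=Z_J(\overline G)$. Consider the three types
$$\mathbf d,\qquad\mathbf d'=\big((d_i)_{i\in I},\,d_J\big),\qquad\mathbf d''=\big(d_I,\,(d_j)_{j\in J}\big).$$
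Their numbers of factorisations are $R(d_I,d_J)$ times $\mathbb E[XY]$, $\mathbb EX$ and $\mathbb EY$, respectively.

Theorem 1, applied to each of the three types, shows that $XY/\mathbb E[XY]$, $X/\mathbb EX$ and $Y/\mathbb EY$ all tend to $1$ in probability. Hence $\mathbb E[XY]\sim\mathbb EX\,\mathbb EY$, that is,
$$R(\mathbf d)\,R(d_I,d_J)\sim R(\mathbf d')\,R(\mathbf d'').$$
The function $\widehat R$ satisfies this relation with equality. By (E1),
$$\gamma(\mathbf d)\sim\gamma(\mathbf d')\,\gamma(\mathbf d'').\tag{6.1}$$

**Conclusion.** By passing to subsequences, it suffices to prove $\gamma(\mathbf d)\to1$ when every ratio $d_i/n$ converges.

First suppose that at least two limits are positive, say those of $d_1/n$ and $d_2/n$. We use induction on $k$. The cases $k\le3$ are (E1) and (E2). For $k\ge4$, apply (6.1) with $I=\{1,3\}$. Both $\mathbf d'$ and $\mathbf d''$ have fewer than $k$ entries, and each has two entries of order $n$. So $\gamma(\mathbf d)\to1$. This settles the first case for every fixed $k$.

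Otherwise one degree, say $d_k$, is $n-o(n)$. Choose an even integer $h\sim n/2$. Applying (E3) to the last factor of each factorisation gives
$$\gamma(d_1,\dots,d_{k-1},h,d_k-h)\sim\gamma(\mathbf d).$$
The left side tends to $1$ by the first case. This proves $R\sim\widehat R$.

Finally, for $d<n-1$, the expected number of $h$-factors of $\mathcal G(n,d)$ is
$$\frac{R(h,\,d-h,\,n-1-d)}{R(d,\,n-1-d)}.$$
The corresponding ratio of values of $\widehat R$ is exactly (1.1). The case $d=n-1$ is (E1). This proves (S3). ∎
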